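# Extendable surface automorphisms beyond genus two: infinitely generated Goeritz groups and the Funayoshi–Koda problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every genus $g\ge4$ we construct Heegaard splittings of closed hyperbolic 3-manifolds whose Goeritz groups are not finitely generated. We also construct handlebody-knots in $S^3$ whose symmetry groups are not finitely generated. We show that the genus $g$ Goeritz group of $S^3$ is not of type $FP_\infty$ for any $g\ge 3$. Finally, in every sufficiently large genus we find a surface automorphism that extends over $S^3$, but not with respect to any Heegaard embedding. This answers the question of Funayoshi and Koda in the negative.

## 1. Introduction

Let $\Sigma$ be a closed connected surface of genus $g\ge2$ separating a closed oriented 3-manifold $M$. Write $\mathcal E(M,\Sigma)\le \mathrm{Mod}(\Sigma)$ for the group of orientation-preserving mapping classes that extend over both sides. If $\Sigma$ is a Heegaard surface, this is the *Goeritz group* of the splitting. Let $\mathcal G_g$ be the Goeritz group of the genus $g$ splitting of $S^3$.

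Following Funayoshi and Koda [FK], an automorphism of $\Sigma$ is *extendable over $S^3$* if it extends to an automorphism of $(S^3,\Sigma)$ for some embedding of $\Sigma$. It is *standardly extendable* if the image of the embedding can be taken to be a Heegaard surface.

### Previously known results

*Goeritz groups.* Minsky asked when Goeritz groups are finite, finitely generated, or finitely presented [Go]. They are finite when the Hempel distance is at least 4 (Namazi [Na], Johnson [Jn]). They are finitely generated for strongly irreducible splittings of irreducible atoroidal manifolds (Iguchi [Ig1]). Whether they are always finitely generated is recorded as open in [El].

*The 3-sphere.* The group $\mathcal G_2$ is finitely presented and virtually free (Akbas [Ak], Cho [Ch]). Freedman and Scharlemann [FS] proved that $\mathcal G_3$ is finitely generated. A recent preprint of Iguchi [Ig2] proves Powell's conjecture, which gives finite generation of every $\mathcal G_g$.

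*Handlebody-knots.* The symmetry group of a handlebody $V\subset S^3$ is the mapping class group of $(S^3,V)$. In genus two it is finitely presented when $V$ is reducible (Koda [Ko]), and finite when $V$ is nontrivial and atoroidal [FK]. Finite generation in general is recorded as open in [Wg].

*Standard extendability.* Extendable automorphisms are standardly extendable if $g\le2$ [FK], or if they are periodic [NWW, WW]. The general case is left open in [FK] and [WW].

### New results

**Theorem A.** *For every $g\ge4$ there is a closed hyperbolic integral homology sphere of Heegaard genus $g$ whose unique genus $g$ splitting has a Goeritz group that is not finitely generated. A finite-index subgroup of this group maps onto a free group of infinite rank.*

*There is a Haken homology sphere with a genus 3 splitting whose Goeritz group is finitely generated but not finitely presented.*

Some authors define the Goeritz group using only homeomorphisms isotopic to the identity of $M$. For hyperbolic $M$ this is a finite-index subgroup, so it is not finitely generated either.

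**Theorem B.** *For every $g\ge 4$ there is a genus $g$ handlebody-knot in $S^3$ whose symmetry group is not finitely generated. In genus 3 there is one whose symmetry group is finitely generated but not finitely presented.*

**Theorem C.** *For every $g\ge3$, the level 3 subgroup $\Gamma\le\mathcal G_g$ has $\dim H_i(\Gamma;\mathbb F_2)=\infty$ for some $i\le 4g-5$. Hence $\mathcal G_g$ is not of type $FP_{4g-5}$, and it has no classifying space with finitely many cells in each dimension.*

**Theorem D.** *There is $g_0$ such that every closed orientable surface $\Sigma$ of genus $g\ge g_0$ has an orientation-preserving automorphism $f$ that is extendable over $S^3$, but no nonzero power of which is standardly extendable. In fact no nonzero power extends for any embedding of $\Sigma$ as a Heegaard surface of an integral homology sphere.*

Our $g_0$ is explicit but large ($g_0<10^8$). We do not settle the Funayoshi–Koda question for $3\le g<g_0$, or decide whether $\mathcal G_g$ is finitely presented.

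Sections 2 and 3 prove Theorems A and B. Sections 4 and 5 are independent of them and have their own notation. A *meridian* of a 3-manifold is an essential simple closed curve in its boundary that bounds a disk in it. We write $T_c$ for the Dehn twist about $c$, and use standard facts on mapping class groups from [FM].

## 2. The groups $K_g$

Let $g\ge3$, and let $a,b\subset\Sigma$ be disjoint curves with connected complement. Surgery on $a$ means cutting along $a$ and attaching two disks $a_\pm$, called *caps*. Let $\Sigma_a$, $\Sigma_b$ and $F$ be the results of surgery on $a$, on $b$, and on both. Then $F$ has genus $g-2$. In this section we treat caps as marked points.

Let $P\le\mathrm{Mod}(\Sigma)$ be the stabilizer of the oriented isotopy classes of $a$ and $b$. Surgery, followed by forgetting the caps, gives homomorphisms $\rho_a:P\to\mathrm{Mod}(\Sigma_a)$ and $\rho_b:P\to\mathrm{Mod}(\Sigma_b)$. Define
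$$K_g=\ker\rho_a\cap\ker\rho_b .$$

**Proposition 2.1.**

1. *If $g\ge4$, then $K_g$ maps onto a free group of infinite rank.*
2. *$K_3$ is finitely generated, and $\dim H_2(K_3;\mathbb Q)=\infty$.*

*Proof.* Cutting gives an exact sequence
$$1\to\langle T_a,T_b\rangle\to P\to \mathrm{PMod}(F;a_\pm,b_\pm)\to1 .$$
Let $\bar K$ be the kernel of the forgetful map
$$\mathrm{PMod}(F;a_\pm,b_\pm)\to \mathrm{PMod}(F;a_\pm)\times\mathrm{PMod}(F;b_\pm).$$
The group $K_g$ maps into $\bar K$. Conversely, if $h\in P$ maps into $\bar K$, then $\rho_a(h)=T_b^m$ and $\rho_b(h)=T_a^n$ for unique $m,n$. So $hT_a^{-n}T_b^{-m}$ is the unique element of $K_g$ with the same image as $h$. Thus $K_g\cong\bar K$.

(1) Let $N$ be the kernel of $\mathrm{PMod}(F;a_+,b_+)\to\mathrm{Mod}(F;a_+)\times\mathrm{Mod}(F;b_+)$. Since $F$ has genus at least 2, the Birman exact sequence gives
$$N=\ker\big(\pi_1(F\setminus b_+,a_+)\to\pi_1(F,a_+)\big).$$
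This is the fundamental group of the plane minus an infinite closed discrete set, so it is free of infinite rank.

The group $N$ is normally generated by the push of $a_+$ around $b_+$. This push is $T_c^{\pm1}$, where $c$ bounds a disk containing $a_+$ and $b_+$. Choose the disk to miss $a_-$ and $b_-$. Then $T_c$ also defines an element of $\bar K$. Its lift $T_cT_a^{-1}T_b^{-1}\in K_g$ is an eyeglass twist in the sense of [FS].

Forgetting $a_-$ and $b_-$ is a surjection onto $\mathrm{PMod}(F;a_+,b_+)$. It takes the normal subgroup $\bar K$ to a normal subgroup that lies in $N$ and contains $T_c$. The image is therefore $N$.

(2) Now $F=\mathbb T=\mathbb C/\mathbb Z^2$. Put $\mathbb T^*=\mathbb T\setminus0$. For $n$ marked points, the kernel of the map from the pure mapping class group to $SL_2(\mathbb Z)$ is $\pi_1(\mathrm{Conf}_n(\mathbb T)/\mathbb T)$. In the coordinates $(a_+,a_-,b_+,b_-)=(0,u,t,t+v)$,
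$$C=\mathrm{Conf}_4(\mathbb T)/\mathbb T=\{(u,v,t)\in \mathbb T^*\times\mathbb T^*\times\mathbb T:\ t\ne 0,\ u-v,\ u,\ -v\}.$$
The space $C\cong\mathrm{Conf}_3(\mathbb T^*)$ is aspherical, and $\bar K$ is the kernel of $\pi_1C\to\pi_1(\mathbb T^*\times\mathbb T^*)$.

Let $\mathbb D\to\mathbb T^*$ be the universal cover, and put $Z=\mathbb D\times\mathbb D\times\mathbb T$. Let $\Delta_1,\dots,\Delta_4\subset Z$ be the graphs $t=0$, $t=u-v$, $t=u$, $t=-v$, and let $\Delta$ be their union. Then $\tilde C=Z\setminus\Delta$ is connected and is a $K(\bar K,1)$.

Each $\Delta_i$ is homeomorphic to $\mathbb R^4$. Since $u,v\neq0$, the sets $\Delta_1\cup\Delta_2$ and $\Delta_3\cup\Delta_4$ are disjoint. The intersection $\Delta_1\cap\Delta_2$ is the locus $u=v$ in $\mathbb D\times\mathbb D$. It is an infinite disjoint union of planes, one for each deck transformation.

By the Mayer–Vietoris sequence with compact supports and rational coefficients, the infinite-dimensional space $H^2_c(\Delta_1\cap\Delta_2)$ injects into $H_c^3(\Delta)$. By duality, $H^3_c(\Delta)\cong H_3(Z,\tilde C)$. This injects into $H_2(\tilde C)$, because $H_3(Z)=0$.

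For finite generation, consider the surjective submersion $\tilde C\to\mathbb D\times\mathbb D$. Over the complement $U$ of the codimension-two locus $u=\pm v$, it is a bundle with fibre a four-punctured torus. The fundamental group of this bundle maps onto $\pi_1\tilde C$. The group $\pi_1U$ is normally generated by small loops around the locus. Local sections lift these to loops that are contractible in $\tilde C$. Hence the fundamental group of the fibre maps onto $\pi_1\tilde C$. ∎

It remains to realize $K_g$ as a finite-index subgroup of the groups in Theorems A and B.

## 3. Proofs of Theorems A and B

If $a$ is a nonseparating meridian of a compact orientable 3-manifold $X$ with $\partial X=\Sigma$, write $X_a$ for $X$ cut along a disk bounded by $a$. Thus $\partial X_a=\Sigma_a$. The first lemma uses the counting argument of [FK, Lemma 1.3].

**Lemma 3.1.** *Let $x$ be a nonseparating meridian of $X$, not isotopic to $a$ and in minimal position with $a$. Then $X_a$ has a meridian $m$ that is either $x$ itself or the union of a subarc of $x$ and an arc in one cap.*

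*Proof.* If $x\cap a=\emptyset$, then $x$ bounds a disk in $X_a$. It cannot bound a disk in $\Sigma_a$. Such a disk would contain zero, one or two caps, making $x$ respectively trivial, isotopic to $a$, or separating.

Otherwise, an outermost arc in a disk bounded by $x$ gives a subarc $\omega\subset x$ with interior disjoint from $a$ and both ends on one cap, say $a_+$. Closing $\omega$ across this cap gives a curve $m$ that bounds a disk in $X_a$.

Suppose that $m$ bounds a disk in $\Sigma_a$. Since there are no bigons, this disk contains $a_-$. For the same reason, every arc of $x\setminus a$ starting on $\partial a_-$ ends on $\partial a_+$. The arc $\omega$ has both ends on $\partial a_+$. So $x$ meets $\partial a_+$ more often than $\partial a_-$, which is absurd. ∎

Let $A$ be a handlebody of genus $g-1$, and let $d$ be distance in the curve graph of $\partial A$. The set $\mathcal D(A)$ of meridians is $Q$-quasiconvex, with $Q$ depending only on $g$ [MM2]. Call a nonseparating curve $b\subset\partial A$ *remote* if
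$$d(b,\mathcal D(A))\ge\max\{2g+1,\;Q+3\}.$$

Minsky, Moriah and Schleimer proved that in every genus at least 2 there are knots in $S^3$ whose exteriors have Heegaard splittings of arbitrarily large distance [MMS, Theorem 3.1]. Taking a nonseparating meridian of the compression body in such a splitting gives the following.

**(∗)** *There is a genus $g-1$ Heegaard splitting $S^3=A\cup B$ with a nonseparating meridian $b$ of $B$ that is remote for $A$.*

The next lemma is a relative form of the finiteness phenomenon in [Na].

**Lemma 3.2.** *If $b$ is remote, only finitely many mapping classes of $\partial A$ preserve $b$ and extend over $A$.*

*Proof.* Otherwise, since mapping class groups are virtually torsion-free, one such class $h$ has infinite order. It is reducible, and its canonical reduction system is disjoint from $b$. After passing to a power, $h$ has a pseudo-Anosov component or a twisting annulus $Y$, with $\partial Y$ disjoint from $b$. For $m\in\mathcal D(A)$, the projection distance $d_Y(m,h^nm)$ tends to infinity.

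By quasiconvexity, a geodesic from $m$ to $h^nm$ stays at distance at least 3 from $b$. So all its vertices cross $\partial Y$. The bounded geodesic image theorem [MM1, Theorem 3.1] says that such a geodesic has uniformly bounded projection to $Y$. This is a contradiction. ∎

**Lemma 3.3.** *Let $a,b\subset\Sigma$ be as in Section 2. Suppose that $a$ is a meridian of a handlebody $V$ bounded by $\Sigma$, and that $b$ is remote for $V_a$. Let $x\ne a$ be a nonseparating meridian of $V$, and realize $a,b,x$ as hyperbolic geodesics.*

*Then $x$ meets $b$. Moreover, there are arcs of $x\setminus b$, disjoint from $a$, whose union $\Gamma_x$ with the caps $b_\pm$ cuts $F$ into open disks.*

*Proof.* Take $m\subset\Sigma_a$ from Lemma 3.1. Since $d(m,b)\ge4$, the curves $m$ and $b$ intersect, and the graph $m\cup b$ cuts $\Sigma_a$ into open disks. In particular, $x$ meets $b$.

At most one edge $e$ of this graph meets a cap $a_\pm$. Every other edge in $m$ is an arc of $x\setminus b$ disjoint from $a$.

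The faces on the two sides of $e$ are distinct. Otherwise some simple closed curve would miss $b$ and cross $m$ exactly once, giving $d(b,m)\le 1+2$. So after deleting $e$ the faces are still open disks. Now perform surgery on $b$. ∎

We also use the following observation.

**(∗∗)** *If $a$ is a meridian of $X$, then every element of $\ker\rho_a$ extends over $X$.*

Indeed, first extend over a collar of $\Sigma$ together with a neighbourhood of the disk bounded by $a$. The induced map of the inner boundary $\Sigma_a$ is isotopic to the identity, so it extends over the rest.

### Proof of Theorem A

Take two copies $(A,b)$ and $(A',a)$ of the pair in (∗). Let $M_1$ be $A$ with a 2-handle attached along $b$. Let $M_2$ be $A'$ with a 2-handle attached along $a$.

Each $M_i$ is the exterior of a genus $g-2$ handlebody in $S^3$. So $H_1(\partial M_i)\to H_1(M_i)\cong\mathbb Z^{g-2}$ is onto, with kernel a Lagrangian summand. Glue $M_1$ to $M_2$ so that the two Lagrangians are complementary over $\mathbb Z$, and so that the four end disks of the 2-handles are disjoint. The result is an integral homology sphere $M=M_1\cup_FM_2$.

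Regard the 2-handle of $M_2$ as a 1-handle attached to $A$, and call the union $V$. Define $W$ symmetrically. Then $M=V\cup_\Sigma W$ is a genus $g$ Heegaard splitting with $V_a=A$ and $W_b=A'$. It is the amalgamation of the evident genus $g-1$ splittings of $M_1$ and $M_2$.

Let $G=\mathcal E(M,\Sigma)$. By (∗∗), $K_g\le G$.

We claim that every $h\in G$ preserves $a$ and $b$. Put $x=h(a)$ and $y=h(b)$, and realize all four curves as geodesics. The curves $x$ and $y$ are disjoint. If $x\neq a$, then $x$ meets $b$ by Lemma 3.3, so $y\ne b$. The converse holds by symmetry.

Suppose then that $x\ne a$ and $y\ne b$. Lemma 3.3 gives subsets $\Gamma_x,\Gamma_y\subset F$, each cutting $F$ into open disks. They are disjoint: $\Gamma_x$ consists of $b_\pm$ and arcs of $x$ missing $a$, while $\Gamma_y$ consists of $a_\pm$ and arcs of $y$ missing $b$. Since $F$ has positive genus, $\Gamma_y$ contains a noncontractible loop. This loop lies in a disk of $F\setminus\Gamma_x$, a contradiction. The claim follows.

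Thus $G\cap P$ has finite index in $G$. Its images under $\rho_a$ and $\rho_b$ are finite by Lemma 3.2. Hence $K_g$ has finite index in $G$, and Proposition 2.1 gives the assertions about $G$.

It remains to check the properties of $M$. In a compression body with a single 2-handle, every meridian can be isotoped off the attaching curve. So the genus $g-1$ splitting of $M_i$ has distance at least $2g$.

A connected essential surface $S$ bounds the distance of any Heegaard splitting by $2-\chi(S)$ [Sc, Theorem 3.1]. So $M_i$ contains no essential sphere, disk, annulus or torus. It follows that $M$ is Haken. If $g\ge4$, then $M$ is also atoroidal, and hence hyperbolic by Thurston's theorem.

Finally, if the splittings of the $M_i$ have distance at least $2g(M_i)+1$, their amalgamation is the unique minimal genus splitting of $M$ [YL]. This applies because $g(M_i)\le g-1$. ∎

### Proof of Theorem B

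Take $S^3=A\cup B$ and $b$ as in (∗). The manifold $B_b$ is a handlebody of genus $g-2\geq1$. By Myers [My, Theorem 1.1], it contains a proper arc $\alpha$ whose exterior $X$ is irreducible, boundary-irreducible, atoroidal and anannular. Choose the endpoints of $\alpha$ away from the caps $b_\pm$. The manifold $X$ is hyperbolic with totally geodesic boundary, so its mapping class group is its finite isometry group.

Let $V=A\cup N(\alpha)$, let $a$ be the meridian of $N(\alpha)$, and let $E$ be the exterior of $V$. Then $V$ has genus $g$, with $V_a=A$ and $E_b=X$. Put $G=\mathcal E(S^3,\partial V)$. Again $K_g\le G$ by (∗∗).

Since $X$ has no meridians, Lemma 3.1 shows that $b$ is the only nonseparating meridian of $E$. By Lemma 3.3, $a$ is the only nonseparating meridian of $V$ disjoint from $b$. So $G$ preserves $a$ and $b$. The group $\rho_a(G\cap P)$ is finite by Lemma 3.2. The group $\rho_b(G\cap P)$ is finite because its elements extend over $X$. Hence $K_g$ has finite index in $G$.

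Restriction to $\partial V$ identifies the orientation-preserving symmetry group with $G$. Indeed, a homeomorphism that is the identity on $\partial V$ can be isotoped rel $\partial V$ to the identity on $V$ and near the disk bounded by $b$. Its restriction to $X$ is isotopic to an isometry, which is trivial on $\partial X$ and hence trivial. This isotopy can be taken rel $\partial X$, because the identity component of the diffeomorphism group of $\partial X$ is contractible.

The full symmetry group contains $G$ with index at most two. Apply Proposition 2.1. ∎

## 4. Proof of Theorem C

Let $S^3=V\cup_\Sigma W$ be the genus $g\ge 3$ splitting. Let $\widehat{\mathcal G}_g$ be the group of mapping classes of $\Sigma$ induced by orientation-preserving diffeomorphisms of $(S^3,\Sigma)$, which may exchange $V$ and $W$. It contains $\mathcal G_g$ with index two. Elements that exchange the sides reverse the orientation of $\Sigma$.

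**Proposition 4.1.** *$\widehat{\mathcal G}_g$ contains infinitely many involutions that are pairwise non-conjugate under $\mathcal G_g$.*

*Proof.* For a smooth orientation-reversing involution $\sigma$ of $\Sigma$, set
$$\Pi(\sigma)=\pi_1V/\langle\!\langle \mathrm{Fix}\,\sigma\rangle\!\rangle .$$
The free homotopy classes of the fixed curves depend only on the mapping class of $\sigma$. To see this, choose an invariant hyperbolic metric. The order-two lifts of $\sigma$ to $\mathbb H^2$ are exactly the reflections in the lifts of the fixed curves. The action of the lifts on $\partial\pi_1\Sigma$ depends only on the mapping class.

So the isomorphism type of $\Pi(\sigma)$ is invariant under conjugation by $\mathcal G_g$. We show that it takes infinitely many values.

The involution $(z,w)\mapsto(w,z)$ of $S^3\subset\mathbb C^2$ exchanges the sides of the torus $|z|=|w|$. Its fixed set is a $(1,1)$-curve on that torus. Take the equivariant connected sum, at fixed points, of $h=g-2$ copies. This gives a genus $h$ splitting $S^3=V_0\cup W_0$ and an orientation-preserving involution $\tau$ exchanging its sides. The fixed set is a circle $O\subset\partial V_0$ meeting a meridian disk of $V_0$ once. Thus $V_0=U\natural V'$, where $U$ is a solid torus with longitude $O$.

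Let $k$ be a nontrivial torus knot. Push one subarc of $k$ to each side of its Heegaard torus. This gives
$$(S^3,k)=(U_1,\alpha_1)\cup(U_2,\alpha_2),$$
where each $\alpha_i$ is a boundary-parallel arc in a solid torus $U_i$. Choose a meridian disk $D$ of $U_2$ that misses a parallelism disk of $\alpha_2$. Then $\alpha_2$ is unknotted in the ball obtained by cutting $U_2$ along $D$. So the exterior of $\alpha_1$ in the ball $U_1\cup N(D)$ is homeomorphic to the exterior of $k$.

Identify $(U_1,\partial D)$ with $(U,O)$, keeping a parallelism disk of $\alpha_1$ away from the disk along which $V'$ is attached. We obtain a boundary-parallel arc $\alpha\subset V_0$ that misses $O$. After a small perturbation, $\alpha\cap\tau\alpha=\emptyset$. Put
$$V_k=\overline{V_0\setminus N(\alpha)}\ \cup\ \tau N(\alpha).$$
This is a handlebody of genus $h+2=g$, and its exterior is $\tau V_k$.

By Waldhausen's uniqueness theorem [Wa], we may identify this splitting with $V\cup W$. Then $\tau$ induces an involution $\sigma_k\in\widehat{\mathcal G}_g$ with fixed curve $O$. Attaching a 2-handle to $V_k$ along $O$ gives the exterior of $k$ with $h$ one-handles attached. Hence
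$$\Pi(\sigma_k)\cong\pi_1(S^3\setminus k)*\mathbb Z^{*h}.$$
The groups of the $(2,p)$ torus knots, for odd $p\geq 3$, are freely indecomposable, noncyclic and pairwise non-isomorphic. The proposition follows from uniqueness of the Grushko decomposition. ∎

We finish with K. Brown's Smith-theoretic argument; compare [Br, §IX.13]. Let $\Gamma$ be the kernel of the action of $\widehat{\mathcal G}_g$ on $H_1(\Sigma;\mathbb F_3)$. It is a torsion-free normal subgroup of finite index, and it lies in $\mathcal G_g$. Its quotient $X=\mathcal T/\Gamma$ of Teichmüller space is a finite-dimensional manifold and a $K(\Gamma,1)$.

Infinitely many of the non-conjugate involutions $\sigma_k$ lie in a single coset of $\Gamma$. They induce the same smooth involution $\bar\sigma$ of $X$. The preimage of $X^{\bar\sigma}$ in $\mathcal T$ is the union of the fixed sets $\mathcal T^\sigma$, as $\sigma$ ranges over the coset.

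These sets are closed and form a locally finite family. They are pairwise disjoint, because $\Gamma$ acts freely. Each $\mathcal T^{\sigma_k}$ is nonempty. So involutions $\sigma_k$ that are not conjugate under $\Gamma$ give different components of $X^{\bar\sigma}$. Thus $X^{\bar\sigma}$ has infinitely many components.

For an involution of a finite-dimensional complex, if the total mod 2 homology of the complex is finite-dimensional, then so is that of the fixed set [Br, §VII.10]. Hence $\dim H_*(\Gamma;\mathbb F_2)=\infty$. Since $\mathrm{cd}\,\Gamma\le \mathrm{vcd}\,\mathrm{Mod}(\Sigma)=4g-5$ [Ha], some $H_i(\Gamma;\mathbb F_2)$ with $i\le4g-5$ is infinite-dimensional. Type $FP_n$ passes to finite-index subgroups, so Theorem C follows. ∎

## 5. Proof of Theorem D

We build $\Sigma$ from 28 pages of an open book, joined near the binding, and let $f$ act by the monodromy on every page. The monodromy is chosen so that any extension of $f$ must again contain products between the pages. The joining pattern then forces their cyclic order, and prevents one side from being a handlebody.

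### 5.1 The open book

Let $F$ be a torus $\mathbb T$ with holes labelled $0,\dots,r$. For $J\subset\{0,\dots,r\}$, let $F_J$ be $F$ with the holes outside $J$ filled in. Put $H_J=H_1(F_J,\partial F_J)$. Collapsing holes to points gives inclusions
$$\mathbb Z^2=H_1(\mathbb T)\subset H_J\subset H_1(F,\partial F).$$
Choose disjoint arcs $\delta_j$ from hole $0$ to hole $j$, for $1\le j\le r$.

Let $\phi$ be a homeomorphism of $F$ that is the identity near $\partial F$. Write $A\in SL_2(\mathbb Z)$ for its action on $H_1(\mathbb T)$. Put $w_0=0$ and $w_j=\phi_*\delta_j-\delta_j\in\mathbb Z^2$. Let $e_1,e_2$ be the standard basis, and let $t_v(u)=u+\det(v,u)v$ be the action of a twist about a curve of class $v$.

**Lemma 5.1.** *For every odd $r\ge3$ there are an open book $(F,\phi)$ of $S^3$ and distinct primes $p_0=2$ and $p_1,\dots,p_r>5$ with the following properties.*

1. *$|\mathrm{tr}A|>2$.*
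2. *Modulo each $p_l$, the matrix $A$ is a nontrivial power of $t_{e_1}$.*
3. *For $i\ne j$, we have $w_i-w_j\notin\langle e_1\rangle$ modulo $p_l$ if and only if $l\in\{i,j\}$.*

*Proof.* We use Hopf plumbing [St]: attaching a 1-handle to the page, and composing the monodromy with $T_c^{\pm1}$ for a curve $c$ crossing the cocore once, preserves the 3-manifold.

Cut $F$ along all the $\delta_j$. On the resulting one-holed torus take the trefoil monodromy $T_{e_2}T_{e_1}$. Given primitive vectors $v_j$, choose curves $c_j\subset F$ of class $v_j$ that cross $\delta_j$ once and miss the other $\delta_i$. Such a curve is obtained by banding a curve in the one-holed torus to hole $j$. Then
$$\phi=T_{c_r}^{-1}\cdots T_{c_1}^{-1}T_{e_2}T_{e_1}$$
is the monodromy of an open book of $S^3$. A direct computation gives
$$w_j=\pm\, t_{v_r}^{-1}\cdots t_{v_{j+1}}^{-1}v_j,\qquad A=t_{w_1}^{-1}\cdots t_{w_r}^{-1}\,t_{e_2}t_{e_1}.$$
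Choosing $v_r,\dots,v_1$ in turn, we can make $w_1,\dots,w_r$ arbitrary primitive vectors, up to signs that do not matter below.

Take distinct primes $q,p_1,\dots,p_r>r+5$. Since $SL_2(\mathbb Z)\to SL_2(\mathbb Z/n)$ is onto for all $n$, we can prescribe the following residues.

* Modulo $2$, let $w_j\equiv e_2$ for all $j\geq1$. Then $A\equiv t_{e_2}^{1-r}t_{e_1}\equiv t_{e_1}$.
* Modulo $p_l$ with $l\ge1$, let $w_l\equiv t_{e_1}^{\,l-r}e_2$, and $w_j\equiv e_1$ for $j\ne 0,l$. Since $t_{w_l}^{-1}t_{e_1}^{\,l-r}\equiv t_{e_1}^{\,l-r}t_{e_2}^{-1}$, we get $A\equiv t_{e_1}^{2-r}$.
* Modulo $q$, let $w_j\equiv e_1$ for all $j\geq1$. Then $\mathrm{tr}A\equiv r+1\not\equiv2$.

This gives (2) and (3). Also $\mathrm{tr}A\ne2$ and $\mathrm{tr}A\equiv2 \pmod{p_1}$, which gives (1). ∎

Extend $\phi$ by the identity to each $F_J$. Call a homeomorphism $\psi:F_J\to F_{J'}$ *compatible* if $\psi_*:H_J\to H_{J'}$ commutes with $\phi_*$.

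It is enough that $\psi_*$ commute with $\phi_*^k$ for some $k\ge1$. Indeed, $\phi_*$ is annihilated by $(t-1)(t-\lambda)(t-\lambda^{-1})$, where $\lambda^{\pm1}$ are the eigenvalues of $A$. These three roots have distinct $k$-th powers. So $\phi_*$ is a real polynomial in $\phi_*^k$, and the polynomial does not depend on $J$.

**Lemma 5.2.**

1. *No arc joining distinct holes of $F_J$ has its class fixed by a nonzero power of $\phi_*$. If $J\neq\emptyset$, then $\phi$ is pseudo-Anosov on $F_J$.*
2. *A compatible homeomorphism takes each pair of distinct holes $\{i,j\}$ to the pair $\{i,j\}$.*
3. *Let $\Psi:F_J\to F_J$ be compatible and orientation-preserving, with mapping torus $E$. If $H_1(\partial E)\to H_1(E)$ is onto, then $J=\{0,\dots,r\}$.*

*Proof.* Let $G=\mathbb Z^2/(A-1)\mathbb Z^2$. If $\delta$ is an arc from hole $i$ to hole $j\ne i$, the class of $(\phi_*-1)\delta$ in $G$ is $w_j-w_i$. By Lemma 5.1, it is nonzero in $G/p_lG$ exactly when $l\in\{i,j\}$. A compatible map induces an automorphism of $G$, so (2) follows.

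In particular $\phi_*\delta\ne\delta$. The maps $\phi_*$ and $\phi_*^k$ have the same fixed vectors, which proves the first part of (1).

Since $A$ is hyperbolic, $\phi$ is not periodic, and a periodic curve must bound a disk in $\mathbb T$. If that disk contained two holes, an arc joining them inside the disk would have a periodic class. So $\phi$ has no reducing curve, which completes (1).

For (3), the composite $H_1(\partial E)\to H_1(E)\to H_1(S^1)$ is onto. So $J\ne\emptyset$, and $J$ does not consist of two holes exchanged by $\Psi$. By (2), $\Psi$ therefore preserves every hole.

Let $B\in SL_2(\mathbb Z)$ be the action of $\Psi$ on $H_1(\mathbb T)$. The centralizer of $A$ has the form $\{\pm C^n\}$. Write $A=\pm C^d$. The exponent $d$ is odd, since $A$ is a transposition in $SL_2(\mathbb F_2)\cong S_3$. Then $B^d=\epsilon A^n$ for some $n$ and some $\epsilon=\pm1$.

Modulo $p_l$, the matrix $B$ commutes with $t_{e_1}$. So it is upper triangular, with both diagonal entries equal to some $s=\pm1$. Since $s=s^d\equiv\epsilon$,
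$$B\equiv\begin{pmatrix}\epsilon&*\\0&\epsilon\end{pmatrix}\pmod{p_l}\quad\text{for every } l .$$

If $|J|=1$, the hypothesis on $E$ forces $\det(B-1)=\pm1$. This is impossible, because $\det(B-1)\equiv0$ or $4 \pmod{p_1}$. So there is an arc $\delta$ from a hole $i\in J$ to a different hole $j\in J$ with $j\ne0$. Modulo $p_j$,
$$(B-1)(\phi_*-1)\delta=(A-1)(\Psi_*-1)\delta\in\langle e_1\rangle,\qquad(\phi_*-1)\delta\notin\langle e_1\rangle .$$
Hence $\epsilon=1$.

Suppose now that $l\notin J$. On $H_J\otimes\mathbb F_{p_l}$, Lemma 5.1 gives $(\phi_*-1)u=\eta(u)e_1$ for a functional $\eta$ with $\eta(e_2)\ne0$. Since $\Psi_*$ commutes with $\phi_*$ and fixes $e_1$, it preserves $\eta$. By the Wang sequence, $\eta$ extends to a class in $H^1(E,\partial E;\mathbb F_{p_l})$. This gives a nonzero homomorphism on $H_1(E)$ that vanishes on $H_1(\partial E)$, a contradiction. ∎

### 5.2 The joining pattern

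Place $\mathbb Z/28$ on a circle. Call the pairs $\{2i,2i+1\}$ *forbidden*. Call a perfect matching *admissible* if it is noncrossing and contains no forbidden pair.

**Lemma 5.3.** *The union of the admissible matchings is a connected graph on $\mathbb Z/28$. Any cyclic order in which they are all noncrossing is the standard order or its reverse.*

*Proof.* We first show that the admissible matchings of an interval of even length between 10 and 16 have connected union.

On $\{1,\dots,2k\}$, start with the pairs $\{2i-1,2i\}$. For $j\ge i+2$, we may replace the $i$-th and $j$-th pairs by $\{2i-1,2j\}$ and $\{2i,2j-1\}$. The union of these matchings is connected for $k\ge4$.

On $\{0,\dots,2k+1\}$, add the pair $\{0,2k+1\}$ to the matchings above. Also use the matching
$$\{0,3\},\{1,2\},\{4,2k+1\},\{5,6\},\dots,\{2k-1,2k\}.$$
The union is again connected for $k\geq 4$. Up to even translation, these are the only two kinds of interval.

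Now let $u,v$ cut the circle into two open intervals $I,I'$ of even length at least 10. Admissible matchings of $I$ and $I'$, together with $\{u,v\}$, form an admissible matching of the circle. Any two consecutive points lie in some such $I$, so the first assertion follows.

Consider a new cyclic order in which all admissible matchings are noncrossing. By connectedness, each of $I$ and $I'$ lies on one side of the chord $\{u,v\}$. Unless $u$ and $v$ are adjacent in the new order, it follows that $I$ and $I'$ are intervals of the new order.

A point has only two neighbours. So, given $i$, at least one of the standard intervals of length 10, 12 or 14 ending at $i+1$ is an interval of the new order. The same holds for those starting at $i$. These two intervals do not cover the circle, so their intersection $\{i,i+1\}$ is an interval of the new order. ∎

### 5.3 The automorphism

List the admissible matchings as $\mu_0,\dots,\mu_r$, **each appearing twice**. Then $r$ is odd. Take the open book of Lemma 5.1. Thus $S^3$ is the union of the mapping torus of $\phi$ and solid tori $N_j=S^1\times D^2$, for $0\le j\le r$.

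Choose pages $S_v$, $v\in\mathbb Z/28$, in cyclic order, each identified with $F$. In $N_j$, join their boundary curves by the annuli $S^1\times(\text{chord})$, one for each chord of $\mu_j$. By Lemma 5.3, the result is a closed connected surface. Its genus is $g_0=14(r+1)+1$. There are $2{,}674{,}440$ noncrossing matchings of 28 points, so $g_0<10^8$.

For $g\geq g_0$, add $g-g_0$ small handles to one annulus inside $N_0$, and call the surface $\Sigma$. The components of $\Sigma\cap N_j$ are the *connectors of colour $j$*.

The map that is $\phi\times\mathrm{id}$ on the mapping torus and the identity on every $N_j$ is an automorphism of $(S^3,\Sigma)$. Let $f$ be its restriction to $\Sigma$. Then $f$ is extendable over $S^3$. It equals $\phi$ on each page and the identity on each connector.

### 5.4 Extensions over a handlebody

We use the characteristic submanifold theory of Jaco–Shalen and Johannson in the following form ([JS], [Jo]; see also [FK, Lemma 1.4]). Let $\kappa$ be a multicurve on the boundary of a handlebody $H$, with $\partial H\setminus\kappa$ incompressible.

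* The pair $(H,\kappa)$ has a characteristic submanifold, unique up to isotopy. It is a disjoint union of essential $I$-bundles and fibred solid tori, and it contains every essential annulus of $(H,\kappa)$ up to isotopy.
* Twists along essential annuli generate a finite-index subgroup of the mapping class group of $(H,\kappa)$.

**Lemma 5.4.** *Suppose that $f^k$, with $k\ge1$, extends over a handlebody $H$ bounded by $\Sigma$. Then there are a perfect matching $x$ of $\mathbb Z/28$ and disjoint product blocks in $H$, one for each pair $\{v,w\}\in x$, with the following properties.*

1. *The block meets $\Sigma$ exactly in $S_v\cup S_w$. Its two ends are $S_v$ and $S_w$, possibly with some holes capped by disks in $H$.*
2. *The homeomorphism between the ends given by the product structure is compatible.*
3. *Some pair of $x$ belongs to an admissible matching.*

*Proof.* Choose a maximal family of disjoint, pairwise non-isotopic meridians of $H$ in the interiors of the connectors. Cut $H$ along disks bounded by them, obtaining a union of handlebodies $H^*$. Since $f$ is the identity on the connectors, the extension induces a homeomorphism $h$ of $H^*$ that is the identity on $\partial H^*$ outside the pages.

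By maximality, each boundary curve of $S_v$ that is a meridian of $H$ bounds a disk in $\partial H^*$. Add these disks to $S_v$, and call the result $S_v^*\cong F_{J_v}$. No boundary curve of $S_v^*$ bounds a disk in $H^*$. By maximality again, the complementary surface $R=\overline{\partial H^*\setminus\bigcup S_v^*}$ is incompressible.

*Step 1: each $S_v^*$ is incompressible.* Call a simple closed curve $c\subset S_v^*$ a *disk curve* if it bounds a disk in $H^*$. The disk curves $c$ and $h(c)$ have algebraic intersection number zero. Since $A^k$ has no rational eigenvector, $c$ bounds a disk in $\mathbb T$. So each lift $\tilde c\subset\mathbb R^2$ encloses a finite set $I(\tilde c)$ of lifted holes of $S_v^*$. This set projects injectively to $\mathbb T$.

Suppose some $I(\tilde c)$ is nonempty, and choose one of least size. It has at least two elements. We claim that no lift of a disk curve $c'$ separates two elements of $I(\tilde c)$. We use induction on $|c\cap c'|$.

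If the curves are disjoint, a separating lift would enclose a proper nonempty subset of $I(\tilde c)$, contrary to minimality. Otherwise, surger a disk bounded by $c'$ along an outermost subdisk of a disk bounded by $c$. This gives two disk curves that meet $c$ less often. Each lift of $c'$ is the sum of lifts of these two curves in the mod 2 homology of the holed plane. The claim follows.

Apply the claim to $c'=h(c)$, which encloses the same holes of $\mathbb T$ as $c$. Some lift $\tilde c'$ then has $I(\tilde c')=I(\tilde c)$. Let $\delta$ be an arc inside $c$ joining two holes. The arcs $\delta$ and $h(\delta)$ have lifts joining the same two lifted holes, so they are homologous in $H_{J_v}$. This contradicts Lemma 5.2(1).

So $S_v^*$ is incompressible. In particular it is not a closed torus, and $J_v\ne\emptyset$.

*Step 2: the blocks.* Let $\mathcal V$ be the characteristic submanifold of $(H^*,\bigcup\partial S_v^*)$. The subsurface $\mathcal V\cap S_v^*$ is invariant under $h$ up to isotopy. It supports a nonzero power of $h|S_v^*$, up to boundary twists. Since $h|S_v^*$ is pseudo-Anosov, this subsurface has a component isotopic to all of $S_v^*$. So $S_v^*$ is a horizontal boundary component of an $h$-invariant $I$-bundle $B_v$.

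Suppose that $B_v$ is twisted. Then the kernel of $H_1(S_v^*;\mathbb Q)\to H_1(B_v;\mathbb Q)$ is the $(-1)$-eigenspace of an orientation-reversing involution. Its image in $H_1(\mathbb T;\mathbb Q)$ is an $A^k$-invariant line, which is impossible.

So $B_v$ is a product. The map $h$ is pseudo-Anosov on its other end too. That end therefore does not lie in $R$, and it equals $S_w^*$ for some $w\ne v$. This defines the matching $x$. The identification of the two ends commutes with $\phi_*^k$, so it is compatible.

*Step 3: property (3).* Arrange that each block meets $\partial H^*$ only in its ends. The vertical sides of the blocks then form a nonempty family of disjoint incompressible annuli in $H^*$.

Such a family is boundary-compressible: take an outermost arc of its intersection with a complete disk system that meets it minimally. The boundary-compressing disk meets $\partial H^*$ in an arc from $\partial S_v^*$ to $\partial S_w^*$, for some $\{v,w\}\in x$. The interior of this arc misses every $\partial S_u^*$, so the arc lies in $R$. Hence a connector joins $S_v$ to $S_w$, which proves (3).

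Finally, shrink the blocks slightly so that the interiors of their caps lie in the interior of $H$. This gives (1). ∎

### 5.5 End of the proof

Suppose that a nonzero power of $f$ extends over a Heegaard splitting $M=V\cup_\Sigma W$ of an integral homology sphere. After squaring and inverting if necessary, some $f^k$ with $k\ge1$ extends over each of $V$ and $W$. Lemma 5.4 gives matchings $x$ and $y$, with blocks in $V$ and $W$ respectively.

The multigraph $x\cup y$ is a union of cycles. For each cycle $Z$, let $Q_Z\subset M$ be the union of its blocks. The $Q_Z$ are disjoint connected 3-manifolds.

*There are no caps.* The boundary of $Q_Z$ is made of vertical annuli and caps. Each component is either a torus formed by a closed chain of annuli, or a sphere formed by a chain with a cap at each end.

Fix $v\in Z$, and let $J$ be the set of holes of $S_v$ that lie on tori. Fill the spheres with balls. The result is the mapping torus $E$ of a homeomorphism of $F_J$. This homeomorphism is the composite of the maps induced by the blocks, so it is compatible. It preserves orientation because $E$ is orientable.

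Since $H_1(M)=0$, the Mayer–Vietoris sequence shows that $H_1(\partial Q_Z)\to H_1(Q_Z)$ is onto. The same then holds for $E$. By Lemma 5.2(3), $J=\{0,\dots,r\}$.

So there are no caps, and by Lemma 5.2(2) every block preserves the labels of the holes. Thus $\partial Q_Z$ consists of one torus of each colour. Since closed surfaces separate $M$, these tori lie on distinct components of the exterior of $Q_Z$.

*There is only one cycle.* Otherwise, by Lemma 5.3, some admissible matching pairs a vertex of a cycle $Z$ with a vertex of another cycle $Z'$. That matching occurs as $\mu_j$ and $\mu_{j'}$ with $j\ne j'$. The two corresponding connectors join $Q_{Z'}$ to the tori of colours $j$ and $j'$ in $\partial Q_Z$. So the connected set $Q_{Z'}$ lies in two different components of the exterior of $Q_Z$, which is absurd.

The single cycle $x\cup y$ defines a cyclic order on $\mathbb Z/28$. Write $Q$ for the union of all the blocks. The boundary curves of the pages appear in this cyclic order on each torus of $\partial Q$.

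*Each $\mu_j$ is noncrossing in this order.* Suppose two connectors $C,C'$ of colour $j$ correspond to crossing pairs. The union of $C$ and an annulus of $\partial Q$ between its boundary curves is a closed surface. Exactly one boundary curve of $C'$ lies on that annulus. Take an arc in $C'$ joining its two boundary curves, and close it up through the interior of $Q$. The resulting loop crosses the closed surface exactly once. This is impossible in $M$.

By Lemma 5.3, $x\cup y$ is the standard cycle on $\mathbb Z/28$. So one of $x$ and $y$ consists entirely of forbidden pairs. This contradicts Lemma 5.4(3), and proves Theorem D. ∎
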